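# Non-Gaussian mode fluctuations of almost integrable billiards

Claude

*Autonomous unpublished manuscript*

**Abstract:**
Aurich, Bäcker and Steiner proposed that a non-Gaussian mode-fluctuation distribution $P(W)$ distinguishes non-chaotic from chaotic systems. The proofs supporting this proposal concern integrable systems, whose levels are counted by lattice points. Here the non-Gaussian behaviour is proven for all almost integrable polygons and all surfaces tiled by a rectangle. These systems are in general not integrable, and they include the isospectral billiard which those authors studied numerically. For each individual system the normalized mode fluctuations are shown to agree in the mean square with the sum over families of periodic orbits, so that diffraction drops out. The variance grows like $\sqrt{x}$, and $W(x)$ has a limit distribution with an explicit negative skewness. For the isospectral billiard, as for every system with a commensurate tile, the density is an entire function, and skewness and kurtosis converge.

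# I Introduction

The mode fluctuations of a quantum billiard are the deviations of its spectral staircase from Weyl's law. According to the conjecture of [1, 2], their normalized distribution $P(W)$ is Gaussian for strongly chaotic systems and non-Gaussian for integrable ones. In [1] this is tested numerically and put forward as a criterion separating chaotic from non-chaotic systems.

On the integrable side there are rigorous results. Heath-Brown [3] obtained the limit distribution for the square torus, and Tsang [4] showed that its third moment is negative. Extensions cover convex ovals and shifted circles [5, 6], surfaces of revolution [7] and Liouville tori [8]. Complete expansions of the Riesz means of the integrable polygons have appeared recently [9]. All these works start from a quantization rule which turns the staircase into a lattice-point count.

One of the five non-chaotic systems of [1], the isospectral billiard of [10], has no such rule. It is pseudo-integrable [11]: its invariant surfaces have genus greater than one, and its corners diffract. Richens and Berry [11] gave the semiclassical contribution of the families of periodic orbits of such billiards, and diffractive corrections were derived in [12]. The rigorous theory [13, 14] describes the wave trace near a fixed orbit length. This does not determine the staircase. At wave number $\lambda$, a smoothing argument needs orbits of length $l$ up to about $\lambda^{1/2}$, whereas the Fresnel width $\sqrt{l/\lambda}$ exceeds the width $1/l$ of a family already for $l>\lambda^{1/3}$. To our knowledge, not even the order of magnitude of the variance has been established for any given non-integrable polygon.

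We prove the limit law for every almost integrable polygon in the sense of Gutkin [15]. The only average is the one over the energy. We express the staircase by a transfer matrix, an idea which goes back to Bogomolny [16] and to Doron and Smilansky [17], and which is developed for barrier billiards in [18]. The new step is a decomposition of the traces of this matrix into blocks of transverse modes of all dyadic sizes. Joining two blocks is a perturbation of small rank, and the resulting corrections are almost orthogonal as functions of the energy. Multiple diffraction is thereby bounded without being computed.

Section II introduces the systems and states the results. Section III constructs the transfer matrix, and sections IV and V decompose and estimate its traces. The distribution $P(W)$ is derived in section VI, and section VII treats examples.

# II General remarks on almost integrable billiards

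A *tiled surface* $X$ consists of $d$ copies of one rectangle. Each right side is glued by a translation to a left side, and each upper side to a lower side. The Laplacian is defined by the Dirichlet form on $H^1(X)$.

Next consider the tiling of the plane generated by reflections from a rectangle, or from a triangle with angles $(\frac\pi2,\frac\pi4,\frac\pi4)$, $(\frac\pi3,\frac\pi3,\frac\pi3)$ or $(\frac\pi2,\frac\pi3,\frac\pi6)$. An *almost integrable billiard* $\Omega$ consists of finitely many tiles, joined along some or all of their common sides. We impose either Dirichlet or Neumann conditions on the whole boundary. A system of either kind is called *commensurate* if its tile is one of the triangles, or a rectangle whose squared side ratio is rational.

The number of levels up to $E=\lambda^2$ is split as

$$N(E)=\overline N(E)+\sqrt\lambda\,\Theta(\lambda),\qquad \overline N(E)=\frac{\mathcal A}{4\pi}E-\frac{\mathcal L}{4\pi}\sqrt E+\mathcal C . \tag{1}$$

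Here $\mathcal A$ is the area. The constant $\mathcal L$ is the perimeter for Dirichlet conditions, minus the perimeter for Neumann conditions, and zero for a surface. The value of $\mathcal C$ is immaterial. As in [1] we use the unfolded energy $x=\overline N(E)$, put $N_{\rm fluc}(x)=\sqrt\lambda\,\Theta(\lambda)$, fix $c>1$ and define

$$D(T):=\frac{3}{2(c^{3/2}-1)T}\int_T^{cT}N_{\rm fluc}(x)^2\,dx,\qquad W(x):=\frac{N_{\rm fluc}(x)}{\sqrt{D(x)}} . \tag{2}$$

The number variance $\Sigma^2(L,T)$ and the variable $\eta_L(x)$ are defined by the same formulas, with $N_{\rm fluc}(x+L)-N_{\rm fluc}(x)$ in place of $N_{\rm fluc}(x)$. Limit distributions refer to $T\to\infty$, where $x/T$ is drawn from any fixed continuous density on $[1,c]$.

For a vector $\mathbf l\neq0$, let $a(\mathbf l)$ be the area of the set of points whose trajectory in the direction of $\mathbf l$ returns to its initial position and direction after the length $|\mathbf l|$. Only a discrete set of vectors contributes. We put

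$$B_l:=\frac{1}{\sqrt{2\pi^3}\;l^{3/2}}\sum_{|\mathbf l|=l}a(\mathbf l),\qquad \Theta_\ell(\lambda):=\sum_{0<l\le\ell}B_l\cos\Big(\lambda l-\frac{3\pi}4\Big), \tag{3}$$

which is the periodic-orbit sum of [11], truncated at length $\ell$. For $j=2,4$ let $\|f\|_j^j:=\Lambda^{-1}\int_\Lambda^{2\Lambda}|f(\lambda)|^j\,d\lambda$. Constants implied by $O$, $\ll$ and $\asymp$ may depend on the system.

**Theorem 1.** *There is an absolute constant $\gamma>0$ such that, for every tiled surface and every almost integrable billiard,*

$$\|\Theta-\Theta_\ell\|_2\ll\ell^{-1/6}\qquad\text{for }1\le\ell\le\Lambda^\gamma . \tag{4}$$

*For commensurate systems the same bound holds for $\|\cdot\|_4$.*

Thus $\Theta$ is almost periodic of Besicovitch class $B^2$, and of class $B^4$ in the commensurate case.

**Theorem 2.** *For each of these systems $s^2:=\frac12\sum_lB_l^2$ is finite and positive, and the following holds.*

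*(i) One has $D(x)\sim s^2\sqrt{4\pi x/\mathcal A}$. The variable $W(x)$ has a limit distribution with mean zero, variance one and third moment*

$$-\frac{3}{4\sqrt2\,s^3}\sum_{l,l'}B_lB_{l'}B_{l+l'}<0 . \tag{5}$$

*In particular, the limit is not Gaussian.*

*(ii) In the commensurate case the third and fourth moments of $W(x)$ converge to those of the limit. The limit has a density $P(W)$ which is an entire function, and $\int_{|W|>u}P(W)\,dW\le\exp(-u^{4-\epsilon})$ for every $\epsilon>0$ and large $u$.*

*(iii) If $L/\sqrt T\to\infty$ and $L/T\to0$, then $\Sigma^2(L,T)\sim2D(T)$. Moreover, $\eta_L$ tends in distribution to the non-Gaussian variable $(W-W')/\sqrt2$, where $W,W'$ are independent copies of the limit in (i).*

# III The transfer matrix

Let $X$ be a tiled surface. After rescaling, its rectangle has width $2\pi\alpha$ and height $2\pi$. We take $\Lambda$ large and $\lambda\in[\Lambda/2,3\Lambda]$, and write $e(t)=e^{2\pi it}$.

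## III.1 Transverse modes and perturbations of small rank

Cutting $X$ along all vertical sides gives $[0,2\pi\alpha]\times Y$, where $Y$ is a union of circles. A function on $Y$ is a map $f:[0,2\pi]\to\mathbf C^d$, and continuity means $f(2\pi)=S'f(0)$ with a permutation matrix $S'$. The cut is closed by the condition $u(0,\cdot)=S\,u(2\pi\alpha,\cdot)$ with a second permutation matrix $S$.

Let $\mathbf u_j$ be orthonormal eigenvectors of $S'$ with eigenvalues $e(\beta_j)$. The momentum $\hat p=-i\,d/dq_2$ on $Y$ has the eigenfunctions $(2\pi)^{-1/2}e^{ipq_2}\mathbf u_j$ with $p\in\beta_j+\mathbf Z$. We label these modes by $p$, counted with multiplicity. Direct integration gives

$$(p'-p)\,S_{pp'}=\frac{e(\beta_{j'}-\beta_j)-1}{2\pi i}\,\langle\mathbf u_j,S\mathbf u_{j'}\rangle . \tag{6}$$

The right-hand side depends only on $j$ and $j'$, so it is a matrix of rank at most $d$.

Let $\Pi_J$ project onto the modes with $p\in J$, and let $\Pi=\Pi_{(-\lambda,\lambda)}$ project onto the open modes. On the open modes put

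$$S_\lambda=\Pi S\Pi,\qquad \kappa=\sqrt{\lambda^2-\hat p^2},\qquad \phi=2\pi\alpha\kappa .$$

We write $C\approx C'$ if $C-C'$ is the sum of an operator of rank $O(\log^3\Lambda)$ and one of norm $O(\Lambda^{-100})$. The first lemma uses the familiar compressibility of Cauchy matrices, see e.g. [19].

**Lemma 1.** *(a) If $J$ is an interval of length $O(\Lambda)$, then $\Pi_JS(1-\Pi_J)$ and $(1-\Pi_J)S\Pi_J$ lie within $\Lambda^{-200}$ of operators of rank $O(\log^2\Lambda)$.*

*(b) There is a unitary $U\approx S_\lambda$ on the open modes which depends only on $\Pi$.*

*(c) One has $\kappa^{1/2}S_\lambda\approx S_\lambda\kappa^{1/2}$.*

*Proof.* (a) Take $p\in J$ and $p'$ beyond one end of $J$, at distances $u$ and $u'$ from that end. There are $O(1)$ modes with $u<1$. For $u_0\le u<2u_0$ expand

$$\frac1{u+u'}=\sum_{i\ge0}\frac{(3u_0/2-u)^i}{(3u_0/2+u')^{i+1}} .$$

By (6), each term yields a matrix of rank at most $d$, and the remainder after $r$ terms has Hilbert–Schmidt norm $O(3^{-r})$. Take $r\asymp\log\Lambda$, and sum over both ends and the $O(\log\Lambda)$ dyadic values of $u_0$.

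(b) By (a), $S_\lambda\approx S_-\oplus1\oplus S_+$, where $S_\pm$ are the compressions of $S$ to $0<\pm p<\lambda$. Again by (a), all but $O(\log^2\Lambda)$ singular values of $S_\pm$ lie within $\Lambda^{-200}$ of one. Replace $S_\pm$ by the unitary factors $U_\pm$ of polar decompositions.

(c) There are $O(1)$ open modes with $|p|>\lambda-1$. Split the remaining range into $O(\log\Lambda)$ intervals $J$, each shorter than a tenth of its distance from $\pm\lambda$. By (a) it suffices to consider the blocks $\Pi_JS\Pi_J$. On $J$ the function $(\lambda^2-p^2)^{1/4}$ lies within $\Lambda^{-100}$ of a Taylor polynomial of degree $r=O(\log\Lambda)$. By (6), the commutator of this polynomial with the block has rank at most $rd$. ∎

The second lemma is a version of Krein's spectral shift argument [20].

**Lemma 2.** *Let $C\approx C'$ be contractions on a space of dimension $n=O(\Lambda)$, and put $g_m=(\operatorname{tr}C^m-\operatorname{tr}C'^m)/m$. For integers $1\le M\le\Lambda$,*

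$$\sum_{m\le M}g_m\ll\log^4\Lambda,\qquad |g_M|+\sum_{M\le m<2M}|g_m|^2\ll\min\Big(1,\frac nM\Big)\log^6\Lambda . \tag{7}$$

*Proof.* Changing $C$ or $C'$ by $O(\Lambda^{-100})$ within the contractions changes $g_m$ by $O(\Lambda^{-99})$. We may therefore assume that both have norm below one and differ by rank $r=O(\log^3\Lambda)$. Put

$$\xi(\theta)=\operatorname{Im}\sum_{m\ge1}g_me^{im\theta}=\operatorname{Im}\operatorname{tr}\big[\log(1-e^{i\theta}C')-\log(1-e^{i\theta}C)\big].$$

Both matrices have the same compression $C_0$ to $\ker(C-C')$. For $|z|\le1$, the ratio $\det(1-zC)/\det(1-zC_0)$ is the determinant of an $r\times r$ Schur complement with positive real part. Its argument, continued from $z=0$, is thus at most $\pi r/2$ in modulus. The same holds for $C'$, so $|\xi|\le\pi r$.

Each eigenvalue contributes at most $2\pi$ to the total variation of $\xi$, which is therefore $O(n)$. Hence $g_m\ll\min(r,n/m)$. The first bound in (7) follows because $\sum_{m\le M}e^{im\theta}$ has $L^1$-norm $O(\log2M)$. For the sum of squares apply Parseval's identity to $\xi(\theta+1/M)-\xi(\theta)$, whose squared $L^2$-norm is $\ll r\min(r,n/M)$. ∎

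## III.2 The spectral staircase

Let $\psi(e^{i\theta})=\frac12-\{\theta/2\pi\}$ be the sawtooth function.

**Proposition 3.** *Let $U$ be as in Lemma 1(b). Outside a set of $\lambda$ of measure $O(\Lambda^{-17})$,*

$$N_X(\lambda^2)=\frac1\pi\operatorname{tr}\phi+\operatorname{tr}\psi(Ue^{i\phi})+\operatorname{tr}\psi(U^*e^{i\phi})+O(\log^3\Lambda). \tag{8}$$

*Proof.* The solution of $u''+u=0$ on $[0,\varphi]$ with end values $f,g$ has

$$\int_0^\varphi(|u'|^2-|u|^2)=Q_\varphi(f,g):=\tfrac12\cot\tfrac\varphi2\,|f-g|^2-\tfrac12\tan\tfrac\varphi2\,|f+g|^2 .$$

On the open modes define the Hermitian form $\widetilde Q(z)=\sum_pQ_{\phi_p}(z_p,(Uz)_p)$.

*The exceptional set.* We discard $\lambda$ if $\lambda^2$ is a level. We also discard it if one of the numbers $\lambda-|p|$ or $\sin\phi_p$, or an eigenvalue of $\widetilde Q$, has modulus below $\Lambda^{-20}$. The zeros of $\lambda-|p|$ and $\sin\phi_p$ divide the range of $\lambda$ into $O(\Lambda^2)$ intervals. On each of them $U$ is constant, $d\phi_p/d\lambda\ge2\pi\alpha$, and hence $d\widetilde Q(z)/d\lambda\le-2\pi\alpha\|z\|^2$. Since $\widetilde Q$ has $O(\Lambda)$ eigenvalues, the discarded set has measure $O(\Lambda^{-17})$.

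*Reduction to the cut.* Every $u\in H^1(X)$ is the sum of a function vanishing on the cut and a solution of $(\Delta+\lambda^2)u=0$ off the cut, with boundary values $f$ and $Sf$. The two parts are orthogonal for the form $\int(|\nabla u|^2-\lambda^2|u|^2)$. As in [21], the min-max principle gives

$$N_X(\lambda^2)=\sum_{|p|<\lambda}\lfloor\phi_p/\pi\rfloor+\operatorname{ind}Q,\qquad Q(f)=\sum_{|p|<\lambda}\kappa_pQ_{\phi_p}\big(f_p,(Sf)_p\big)+Q_{\rm cl}(f). \tag{9}$$

Here ind is the maximal dimension of a subspace on which the form is negative definite. With $\mu=\sqrt{p^2-\lambda^2}$, a closed mode contributes to $Q_{\rm cl}$ the amount

$$\tfrac\mu2\coth(\pi\alpha\mu)\,|f_p-(Sf)_p|^2+\tfrac\mu2\tanh(\pi\alpha\mu)\,|f_p+(Sf)_p|^2 .$$

This lies between $\Lambda^{-20}$ and $O(|p|)$ times $|f_p|^2+|(Sf)_p|^2$.

*Comparison of $Q$ and $\widetilde Q$.* Put $z=\kappa^{1/2}\Pi f$, so that $\|\Pi f\|^2\le\Lambda^{10}\|z\|^2$. By Lemma 1 there is a subspace $\mathcal K$ of codimension $O(\log^3\Lambda)$ on which both $\kappa^{1/2}\Pi Sf-Uz$ and $(1-\Pi)S\Pi f$ have norm $O(\Lambda^{-99}\|f\|)$. On $\mathcal K$, therefore,

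$$Q(f)=\widetilde Q(z)+Q_{\rm cl}(f)+O(\Lambda^{-78}\|f\|^2)\ge\widetilde Q(z)-\Lambda^{-60}\|z\|^2 .$$

The map $f\mapsto z$ is thus injective on any subspace of $\mathcal K$ on which $Q$ is negative definite. As $\widetilde Q$ has no eigenvalue of modulus below $\Lambda^{-20}$, we get $\operatorname{ind}Q\le\operatorname{ind}\widetilde Q+O(\log^3\Lambda)$.

Conversely, take $f=\Pi f\in\mathcal K$ with $f(0)=0$, which imposes $d$ further conditions. Then $Sf$ lies in the domain of $\hat p$, and $\hat pSf=S\hat pf$. Hence

$$Q_{\rm cl}(f)\ll\|(1-\Pi)Sf\|\,\|\hat pf\|\ll\Lambda^{-98}\|f\|^2,$$

and $Q(f)\le\widetilde Q(z)+\Lambda^{-60}\|z\|^2$. Altogether $\operatorname{ind}Q=\operatorname{ind}\widetilde Q+O(\log^3\Lambda)$.

*The index of $\widetilde Q$.* Let $\mathcal P=-i\,d/dt$ act on the intervals $[0,\phi_p]$, with the self-adjoint condition that the vector of initial values is $U$ times the vector of final values. The argument for (9), applied to $\mathcal P^2-1$, shows that $\sum\lfloor\phi_p/\pi\rfloor+\operatorname{ind}\widetilde Q$ is the number of eigenvalues $k\in(-1,1)$ of $\mathcal P$.

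These are the $k$ for which $Ue^{ik\phi}$ has the eigenvalue one. The eigenphases of this matrix increase strictly with $k$, and their sum grows by $2\operatorname{tr}\phi$ on $[-1,1]$. Counting their passages through $2\pi\mathbf Z$, as is done for quantum graphs [22], gives

$$\frac1\pi\operatorname{tr}\phi+\operatorname{tr}\psi(Ue^{i\phi})-\operatorname{tr}\psi(Ue^{-i\phi}).$$

Since $\psi$ is odd in $\theta$, this proves (8). ∎

Because $N=O(\Lambda^2)$, sets of measure $O(\Lambda^{-17})$ do not affect (4) in either norm.

## III.3 Desymmetrization

Let $\Omega$ be an almost integrable billiard, and let $G$ be the dihedral group of linear parts of the reflection group of the tiling. The usual unfolding [23] glues the copies $g\Omega$, $g\in G$, by translations into a surface $X$ on which $G$ acts. The Neumann and Dirichlet problems on $\Omega$ are the symmetry classes of $X$ with the characters $1$ and $\det g$.

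Put the origin at a vertex of the tiling. The vertices generate a $G$-invariant lattice $\Gamma$, and $X$ covers $\mathbf R^2/\Gamma$ with branching only above $0$. For any reflection $r\in G$, the lattice $\frac12(1+r)\Gamma+\frac12(1-r)\Gamma$ is rectangular and contains $\Gamma$. So $X$ is a tiled surface whose horizontal direction is the axis of $r$. It is commensurate if $\Omega$ is.

**Proposition 4.** *Outside a set of $\lambda$ of measure $O(\Lambda^{-17})$,*

$$N_\Omega(\lambda^2)=\frac{N_X(\lambda^2)}{|G|}-\frac{\mathcal L}{4\pi}\lambda+O(\log^3\Lambda). \tag{10}$$

*Proof.* Let $N_g$ be the trace of $g$ on the span of the eigenfunctions of $X$ with $E\le\lambda^2$. Then $|G|N_\Omega$ is the sum of $N_g$ over the rotations, plus (Neumann) or minus (Dirichlet) the sum over the reflections.

*Rotations.* Let $N^{(j)}$ count the levels belonging to the $j$th character of the cyclic rotation subgroup. Let $u$ be a combination of such eigenfunctions with $0<E\le\lambda^2$. Near a cone point of angle $2\pi k$, an eigenfunction is a series in $J_{|n|/k}(\sqrt E\varrho)e^{in\vartheta/k}$ in polar coordinates. Require the terms $\varrho^{|n|/k}e^{in\vartheta/k}$ of $u$ with $0<|n|<k$ to vanish. These are $O(1)$ conditions, and under them $u'=(\partial_1+i\partial_2)u$ lies in $H^1(X)$.

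Functions vanishing near the cone points are dense in $H^1(X)$. Integration by parts therefore gives $\|(\partial_1\pm i\partial_2)f\|=\|\nabla f\|$ on $H^1(X)$, cf. [24]. Hence

$$\|\nabla u'\|=\|\Delta u\|\le\lambda\|\nabla u\|=\lambda\|u'\| .$$

The map $u\mapsto u'$ is injective and leads to the next character, so $N^{(j+1)}\ge N^{(j)}-O(1)$ by min-max. Going once round the cycle shows that all $N^{(j)}$ agree up to $O(1)$. The rotations thus contribute $\frac12|G|N^{(0)}=N_X+O(1)$.

*Reflections.* Take the axis of $r$ horizontal. Then $r$ acts through an involution of $Y$ which commutes with $S$ and reverses $\hat p$. Choose $U_-=rU_+r$ in Lemma 1(b). The comparison of $Q$ with $\widetilde Q$ then holds separately for even and odd functions. Apart from the modes $p=0$, the even and odd parts of $\widetilde Q$ are both equivalent to its part on $p>0$. Their indices thus differ by $O(1)$.

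In the first term of (9) only $p=0$ distinguishes the two parities. It gives $n_r\lfloor2\alpha\lambda\rfloor$, where $n_r$ is the number of circles of $Y$ preserved by $r$. Each such circle contains two fixed points, so the fixed set of $r$ has length $|{\rm Fix}\,r|=4\pi\alpha n_r$. Hence

$$N_r=\frac{|{\rm Fix}\,r|}{2\pi}\lambda+O(\log^3\Lambda).$$

The fixed sets of all reflections together have length $\frac12|G||\mathcal L|$, and (10) follows. ∎

One has $a_X(\mathbf l)=\sum_{g\in G}a_\Omega(g\mathbf l)$, so the amplitudes $B_l$ of $\Omega$ are those of $X$ divided by $|G|$. It therefore suffices to prove Theorem 1 for tiled surfaces.

# IV Decomposition of the traces into blocks

Let $\epsilon>0$ be a small absolute constant, to be fixed in section V.3. We write $f\lesssim g$ if $f\ll\Lambda^{O(\epsilon)}g$, with an absolute constant in the exponent. Let $M_0\asymp\Lambda^{1/2+\epsilon}$ be a power of two. Vaaler's inequality [25] states that $\psi^-\le\psi\le\psi^+$, where

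$$\psi^\pm(e^{i\theta})=\pm\frac1{2M_0}+\frac1\pi\operatorname{Im}\sum_{1\le m<M_0}w^\pm\Big(\frac m{M_0}\Big)\frac{e^{im\theta}}m,\qquad w^\pm(t)=\pi t(1-t)(\cot\pi t\pm i)+t .$$

The functions $w^\pm$ are smooth on $[0,1]$, and $w^\pm(0)=1$.

We insert these bounds into (8). By Lemma 2 and partial summation, $U$ may then be replaced by $S_\lambda$ at the cost $O(\log^4\Lambda)$. The two resulting traces are equal by transposition, since $S$ is real orthogonal and $\Pi e^{i\phi}$ is a function of the real symmetric operator $\hat p^2$. Thus, up to $O(\Lambda^{1/2-\epsilon})$, the staircase lies between the two quantities

$$\frac1\pi\operatorname{tr}\phi+\frac2\pi\operatorname{Im}H^\pm,\qquad H^\pm:=\sum_{1\le m<M_0}\frac{w^\pm(m/M_0)}m\operatorname{tr}\mathcal T^m,\qquad \mathcal T:=S_\lambda e^{i\phi}. \tag{11}$$

It suffices to prove (4) with either of them in place of $N_X$. We drop the sign and write $w_m$ for the weights.

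Extend $\mathcal T$ by zero to the closed modes. For integers $n<n'$ let

$$\tau_m(n,n')=\frac1m\operatorname{tr}\big(\Pi_{[n,n')}\mathcal T\,\Pi_{[n,n')}\big)^m .$$

Put $g_{m,1}(n)=\tau_m(n,n+1)$, and for $K=2,4,8,\dots$

$$g_{m,K}(n)=\tau_m(n-\tfrac K2,n+\tfrac K2)-\tau_m(n-\tfrac K2,n)-\tau_m(n,n+\tfrac K2). \tag{12}$$

This measures the effect of joining two blocks at $n$, and it vanishes for $|n|>\lambda+1$. We have the exact identity

$$\frac1m\operatorname{tr}\mathcal T^m=\sum_{K=1,2,4,\dots}\frac1K\sum_{n\in\mathbf Z}g_{m,K}(n). \tag{13}$$

Indeed, the partial sum up to $K$ telescopes to $K^{-1}\sum_n\tau_m(n,n+K)$. For large $K$, there are $K-O(\Lambda)$ windows containing all open modes, and only $O(\Lambda)$ other windows contain any.

By Lemma 1(a), Lemma 2 applies to every $g_{m,K}(n)$, in dimension at most $dK$. In particular, $\sum_mw_mg_{m,K}(n)\ll\log^4\Lambda$ for any subinterval of $1\le m<M_0$.

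To separate the grazing modes, choose a smooth $\chi\ge0$ supported in $[\frac12,2]$ with $\sum_{j\in\mathbf Z}\chi(2^ju)=1$ for $u>0$. For $\sigma=1,\frac12,\frac14,\dots$ put $\chi_\sigma(t)=\chi(\sqrt{1-t^2}/\sigma)$, extended by zero to $|t|\ge1$. Its support has measure $O(\sigma^2)$. For dyadic $K,M,\sigma$ with

$$1\le M<M_0,\qquad 1\le K\le M_0\sigma^2 \tag{14}$$

define

$$H_{K,M,\sigma}(\lambda)=\frac1K\sum_{M\le m<2M}w_m\sum_n\chi_\sigma(n/\lambda)\,g_{m,K}(n).$$

Then

$$|H_{K,M,\sigma}|\lesssim\Lambda\sigma^2/K . \tag{15}$$

For given $K$, the restriction (14) affects only the $n$ with $1-n^2/\lambda^2\le4K/M_0$. Of these, $O(\min(\Lambda,K\Lambda/M_0))$ contribute. Summing over $K$ in (13), we obtain

$$H=\sum_{K,M,\sigma}H_{K,M,\sigma}+O(\Lambda^{1/2-\epsilon}\log^5\Lambda), \tag{16}$$

where the sum has $O(\log^3\Lambda)$ terms.

# V Mean values of the blocks

## V.1 Poisson summation

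Fix a triple satisfying (14) and put

$$Z=\max(K,M),\qquad V=\frac M\sigma,\qquad F=\frac{\Lambda M}{\sigma^3},\qquad y=\frac{MK^2}{\Lambda\sigma^3},\qquad \rho=\Lambda^\epsilon\sqrt{\frac{1+y}F}.$$

From (14) one has

$$\sigma\ge M_0^{-1/2},\qquad V\ll\Lambda^{4/5},\qquad 1+y\lesssim\Lambda^{1/2}\sigma,\qquad K/\Lambda\le\rho=o(\sigma^2). \tag{17}$$

In particular, all modes of the blocks in $H_{K,M,\sigma}$ are open.

Let $h(t)=\alpha\sqrt{1-t^2}$. Multiplication by $e^{inq_2}$ commutes with $S$ and shifts $\hat p$ by the integer $n$. Consequently

$$g_{m,K}(n)=e\big(m\lambda h(n/\lambda)\big)\,G_m(n/\lambda,\lambda),$$

where $G_m(t,\lambda)$ is defined like $g_{m,K}(0)$, with $\mathcal T$ replaced by $S\,e(\Phi)$ and

$$\Phi=\lambda h(t+\hat p/\lambda)-\lambda h(t).$$

This makes sense for all real $t\in\operatorname{supp}\chi_\sigma$. Since $e(\Phi)$ is diagonal and unitary on the block, Lemma 2 gives, for $M\le m<2M$,

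$$|G_m|\lesssim K/Z,\qquad \sum_{M\le m<2M}|G_m|^2\lesssim K/Z . \tag{18}$$

The entries of $\Phi$ are $\int_0^ph'(t+u/\lambda)\,du$ with $|p|\le K$, and $h^{(j)}\ll\sigma^{1-2j}$. For $j\ge1$ this gives $\partial_t^j\Phi\ll(K/\sigma^3)^j$ and $M\partial_\lambda^j\Phi\ll y\Lambda^{-j}$. Differentiating the matrix products, we find

$$\partial_t^jG_m\ll K(MK/\sigma^3)^j,\qquad \partial_\lambda^jG_m\ll K\big((1+y)/\Lambda\big)^j . \tag{19}$$

Poisson summation in $n$ yields

$$H_{K,M,\sigma}=\frac\lambda K\sum_{M\le m<2M}w_m\sum_{k\in\mathbf Z}\int\chi_\sigma(t)\,G_m(t,\lambda)\,e(\lambda f_v(t))\,dt,\qquad f_v(t)=mh(t)+kt, \tag{20}$$

with $v=(\alpha m,k)$. The concave function $f_v$ attains its maximum $|v|$ at $t_v=k/|v|$.

Within $O(\rho)$ of the support one has $-\lambda f_v''\asymp F$ and $\lambda f_v^{(j)}\ll F\sigma^{4-2j}$ for $j\ge2$. On the support, therefore, $|\lambda f_v'|\gg F\rho$ whenever $|t-t_v|\ge\rho$. Both $MK/\sigma^3$ and $1/\rho$ are at most $\Lambda^{-\epsilon}F\rho$. So each integration by parts in this region gains a factor $\Lambda^{-\epsilon}$. If $|k|$ exceeds a large multiple of $V$, then $|\lambda f_v'|\gg\Lambda|k|$, which makes the errors summable.

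Let $\omega$ be a smooth cutoff, equal to one on $[-1,1]$ and supported in $[-2,2]$. Up to an error smaller than any power of $\Lambda$, we have shown that

$$H_{K,M,\sigma}=\sum_vb_v(\lambda)\,e(\lambda|v|),\qquad b_v=\frac{\lambda w_m}K\int\omega\Big(\frac{t-t_v}\rho\Big)\chi_\sigma G_m\,e\big(\lambda(f_v-|v|)\big)\,dt . \tag{21}$$

Since $\sqrt{1-t_v^2}=\alpha m/|v|$, only $O(MV)$ vectors occur, all with $|v|\asymp V$. The first bound in (18) gives

$$|b_v|\lesssim\Lambda\rho/Z\lesssim\sqrt{\Lambda(1+y)}\;(M/Z)\,V^{-3/2}. \tag{22}$$

We also have

$$\sum_v|b_v|^2\lesssim\Lambda\sigma/Z . \tag{23}$$

For $y\le1$ this follows by summing (22), which gives $\Lambda M\sigma^2/Z^2$. For $y>1$ one has $\rho\lesssim K/\Lambda$. As $k=-mh'(t_v)$, for given $m$ and $t$ the number of $k$ with $|t-t_v|\le2\rho$ is $\ll1+\rho M/\sigma^3\lesssim1/\sigma$, by (14). The Cauchy–Schwarz inequality and the second bound in (18) then give

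$$\sum_v|b_v|^2\lesssim\frac{\Lambda^2\rho}{K^2}\cdot\frac1\sigma\cdot\sigma^2\cdot\frac KZ\lesssim\frac{\Lambda\sigma}Z .$$

## V.2 Almost orthogonality

We use two known counting results.

(A) The number of $v\in\alpha\mathbf Z\times\mathbf Z$ with $|v|\le V$ is $\pi V^2/\alpha+O(V^{2/3})$ [26]. Hence an annulus of radius $\asymp V$ and width $O(V^{-1/3})$ contains $O(V^{2/3})$ of them.

(B) The number of integer quadruples in $(n,2n]$ with $|\sqrt{n_1}+\sqrt{n_2}-\sqrt{n_3}-\sqrt{n_4}|\le\delta$ is $O(n^{2+\epsilon}+\delta n^{7/2+\epsilon})$ [27, Theorem 2].

In the commensurate case $|v|^2$ is a fixed multiple of an integer, and each value is taken $O(V^\epsilon)$ times by the divisor bound. In the incommensurate case each value is taken at most four times.

From now on $\|\cdot\|_*$ denotes $\|\cdot\|_2$, or also $\|\cdot\|_4$ if $X$ is commensurate.

**Proposition 5.** *For every triple satisfying (14), one has $\|H_{K,M,\sigma}\|_*\lesssim\Lambda^{1/2}(\sigma/Z)^{1/64}$.*

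*Proof.* In (21) one has $f_v-|v|\ll F\rho^2/\Lambda=\Lambda^{2\epsilon-1}(1+y)$. Together with (19) this shows that

$$\partial_\lambda^jb_v\ll\Lambda(\Lambda^{-\epsilon}\delta)^j,\qquad \delta:=\Lambda^{3\epsilon-1}(1+y).$$

Majorize $[\Lambda,2\Lambda]$ by a smooth weight supported in $[\Lambda/2,3\Lambda]$, and expand the second or fourth power of the modulus of (21). By repeated integration by parts, terms whose total frequency exceeds $\delta$ in modulus are negligible. By (17), $\delta\lesssim\Lambda^{-1/2}\sigma$. Hence $\delta V\lesssim1$, and $\delta\ll V^{-1/3}$ for small $\epsilon$.

By (A), each $v$ is paired with $O(V^{2/3})$ others. Since $V\le Z/\sigma$, (23) gives

$$\|H_{K,M,\sigma}\|_2^2\lesssim V^{2/3}\Lambda\sigma/Z\le\Lambda(\sigma/Z)^{1/3}.$$

Now let $X$ be commensurate. Because $\delta V\lesssim1$, each $v$ has $\lesssim1$ partners, and so $\|H_{K,M,\sigma}\|_2^2\lesssim\Lambda\sigma/Z$. Combining this with (15) gives

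$$\|H_{K,M,\sigma}\|_4^4\lesssim\frac{\Lambda^3\sigma^5}{K^2Z}\le\frac{\Lambda^2}y .$$

Alternatively, split the values of $|v|^2$ into $O(1)$ dyadic ranges and use (22) and (B). Since $V/\Lambda\ll V^{-1/4}$, this gives

$$\|H_{K,M,\sigma}\|_4^4\lesssim\Lambda^2(1+y)^2\Big(\frac MZ\Big)^4\big(V^{-2}+\delta V\big)\lesssim\Lambda^2(1+y)^3\Big(\frac\sigma Z\Big)^{1/4}.$$

Use the first of these two bounds if $y\ge(Z/\sigma)^{1/16}$, and the second otherwise. ∎

## V.3 The periodic-orbit sum

Let $R\asymp\Lambda^{\gamma_0}$ be a power of two, with $\gamma_0>0$ small. Call a triple *short* if $K\le R$, $M<R$ and $\sigma\ge1/R$. Short triples satisfy (14), and every other triple has $Z/\sigma\ge R$.

For a short triple, only $|k|\ll R^2$ matters in (20). The $t$-derivatives of any fixed order of the amplitude and of $f_v$, and also $1/|f_v''|$, are bounded by fixed powers of $R$. We can thus apply the ordinary stationary phase formula, with $-f_v''(t_v)=|v|^3/(\alpha m)^2$. At the stationary point, $\Phi=-k\hat p/m+O(R^5/\Lambda)$.

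Consider therefore the operator $\mathcal T_v=S\,e(-k\hat p/m)$. The trace of the $m$th power of its compression to $[n,n+K)$ does not depend on the integer $n$, because $e(-kn/m)^m=1$. So the sum over $K\le R$ telescopes, and

$$\sum_{\rm short}H_{K,M,\sigma}=\alpha\sqrt\lambda\sum_{1\le m<R}\sum_k\frac{\nu'(v)}{|v|^{3/2}}\,e\Big(\lambda|v|-\frac18\Big)+O(R^{C_1}). \tag{24}$$

Here $C_1\ge6$ is an absolute constant, and

$$\nu'(v)=w_m\sum_{\sigma\ge1/R}\chi_\sigma(t_v)\cdot\frac1R\operatorname{tr}\big(\Pi_{[0,R)}\mathcal T_v\Pi_{[0,R)}\big)^m .$$

These coefficients are bounded, and they vanish unless $|v|\ll R^2$.

The factor $e(-k\hat p/m)$ translates $Y$ by $2\pi k/m$, and $S$ carries the result across the cut. Thus $\mathcal T_v$ is the transport by the classical return map in the direction $v$. Its $m$th power is multiplication by a piecewise constant permutation matrix, whose trace counts the closed trajectories. The average of this trace over $[0,2\pi]$ is

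$$\nu(v):=\frac{a(2\pi v)}{4\pi^2\alpha}\le d,$$

and evaluation in the mode basis gives $\operatorname{tr}(\Pi_{[0,R)}\mathcal T_v^m)=R\,\nu(v)$.

By Lemma 1(a), $(1-\Pi_{[0,R)})S\Pi_{[0,R)}$ has trace norm $O(\log^2\Lambda)$. Removing the inner projections one at a time, we get

$$\nu'(v)=\nu(v)+O\big(|v|R^{-1}\log^2\Lambda\big)\qquad\text{for }|v|\le R^{1/2}. \tag{25}$$

In these units (3) reads

$$\Theta_\ell(\lambda)=\frac\alpha\pi\sum_{0<2\pi|v|\le\ell}\frac{\nu(v)}{|v|^{3/2}}\cos\Big(2\pi\lambda|v|-\frac{3\pi}4\Big),\qquad v\in\alpha\mathbf Z\times\mathbf Z .$$

Let $\ell\le R^{1/2}$, and insert (24) into (11). Since $\nu(-v)=\nu(v)$, the terms with $2\pi|v|\le\ell$ reproduce the part $m\ne0$ of $\Theta_\ell$. By (25) the error is $O(\ell^{3/2}R^{-1}\log^2\Lambda)$.

We divide the other terms of (24) by $\sqrt\lambda$ and split them into dyadic ranges $|v|\asymp V\ll R^2$. Their coefficients are now constant. A majorant weight whose Fourier transform has compact support leaves only total frequencies $O(1/\Lambda)$. By (A), each range has mean square $\ll V^{2/3}V^{-1}$. In the commensurate case, (B) bounds its fourth moment by $V^{O(\epsilon)}(V^{-2}+V/\Lambda)\ll V^{-1}$. These terms therefore have total norm $O(\ell^{-1/6})$.

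The part $m=0$ comes from the first term of (11). Poisson summation and $\sum_je(k\beta_j)=\operatorname{tr}S'^k=\nu(0,k)$ give

$$\frac1\pi\operatorname{tr}\phi=\frac{\mathcal A}{4\pi}\lambda^2+\alpha\lambda\sum_{k\ne0}\nu(0,k)\frac{J_1(2\pi|k|\lambda)}{|k|}.$$

By the asymptotics of $J_1$, this supplies Weyl's term and the missing part of $\Theta_\ell$, with an error $O(\ell^{-1/2})$ in $\Theta$.

Collecting these estimates, and using (16) and Proposition 5 for the triples which are not short, we arrive at

$$\|\Theta-\Theta_\ell\|_*\ll\ell^{-1/6}+\frac{\ell^{3/2}\log^2\Lambda}R+\frac{R^{C_1}}{\Lambda^{1/2}}+\frac{\Lambda^{O(\epsilon)}}{R^{1/64}}+\frac{\log^5\Lambda}{\Lambda^\epsilon}.$$

Take $\gamma_0=1/(4C_1)$. Then choose $\epsilon$ so small that the fourth term is a negative power of $\Lambda$. Finally choose $\gamma$ so small that the first term dominates for $\ell\le\Lambda^\gamma$. This proves Theorem 1. ∎

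# VI The mode-fluctuation distribution $P(W)$

The passage from Theorem 1 to Theorem 2 follows the methods developed for lattice points in [3, 5, 6, 28].

Let $\mathbf G$ be the compact dual of the discrete group generated by the lengths $l$, with Haar measure and characters $z_l$. By the Kronecker–Weyl theorem, $(e^{i\lambda l})_l$ becomes equidistributed in $\mathbf G$. Define on $\mathbf G$

$$\Theta_\infty=\sum_lB_l\operatorname{Re}\big(e^{-3\pi i/4}z_l\big).$$

The multiplicity bounds of section V.2 give $B_l\ll l^{-3/2+\epsilon}$ for every $\epsilon>0$, and there are $O(\ell^2)$ lengths below $\ell$. Thus $\sum B_l^{3/2}<\infty$, and the series converges in $L^3(\mathbf G)$ by the Hausdorff–Young inequality.

All $B_l$ are non-negative. Moreover $\nu(d!\,v)=d$, because the $d!$th power of a permutation of $d$ objects is the identity. Hence

$$B_l\gg l^{-3/2}\qquad\text{whenever }l=2\pi\,d!\,|v| . \tag{26}$$

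*Proof of (i).* For fixed $\ell$, the distribution and the moments of $\Theta_\ell$ tend to those of the corresponding partial sum of $\Theta_\infty$, for any continuous averaging density. By (4) we may let $\ell\to\infty$. So $\Theta$ tends in distribution to $\Theta_\infty$, and its mean square tends to $s^2$. Since $\lambda\sim\sqrt{4\pi x/\mathcal A}$, definition (2) gives the asymptotics of $D$, and $W=(1+o(1))\Theta/s$.

In the third moment of $\Theta_\infty$, a product of three cosines survives only if one length is the sum of the other two. The longest length can take three positions, and the mean of the product is $\frac14\cos\frac{3\pi}4$. This gives (5), and the sum is positive by (26).

*Proof of (ii).* The moments converge by the $\|\cdot\|_4$ version of (4). Up to a common factor, the lengths are $j\sqrt q$ with $j\in\mathbf N$ and $q$ square free. The numbers $\sqrt q$ are rationally independent. Hence $\Theta_\infty=\sum_q\Theta^{(q)}$ is a sum of independent centred variables with $|\Theta^{(q)}|\ll q^{-3/4+\epsilon}$.

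By (26), there are $\gg n^{1-\epsilon}$ integers $j^2q\in[n,2n]$ with amplitude $\gg n^{-3/4}$. Only $O(\sqrt{nq_0})$ of them have $q\le q_0$. Taking $n=q_0^{1+5\epsilon}$, we find

$$\sum_{q>q_0}\operatorname{Var}\Theta^{(q)}\gg q_0^{-1/2-O(\epsilon)}.$$

If $|u|\sup|\Theta^{(q)}|\le1$, the characteristic function of $\Theta^{(q)}$ at $u$ is at most $\exp(-\frac13u^2\operatorname{Var}\Theta^{(q)})$ in modulus. This applies to all $q>q_0=|u|^{4/3+O(\epsilon)}$. For large $|u|$, the characteristic function of $\Theta_\infty$ is thus bounded by $\exp(-|u|^{4/3-O(\epsilon)})$, and Fourier inversion gives an entire density.

For the tails, choose $q_0=u^{4-O(\epsilon)}$ such that $\sum_{q\le q_0}\sup|\Theta^{(q)}|\le u/2$. One has $\sum_{q>q_0}\sup|\Theta^{(q)}|^2\ll q_0^{-1/2+2\epsilon}$. Hoeffding's inequality then bounds the probability of $|\Theta_\infty|>u$ by $\exp(-u^{4-O(\epsilon)})$.

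*Proof of (iii).* For fixed real $(\mu,\mu')\ne(0,0)$ consider the phase $\mu\lambda(x)+\mu'\lambda(x+L)$ on $[T,cT]$. For large $T$ its derivative is monotone. The derivative is of size $T^{-1/2}$ if $\mu+\mu'\ne0$, and of size $LT^{-3/2}$ otherwise. In both cases $T$ times the derivative tends to infinity, so the average of the exponential of $i$ times the phase tends to zero.

The pair $\lambda(x),\lambda(x+L)$ therefore becomes equidistributed in $\mathbf G\times\mathbf G$. By (4), the two values of $\Theta$ converge to independent copies of $\Theta_\infty$, together with their second moments. This gives both limits. By Cramér's decomposition theorem, $W-W'$ could be Gaussian only if $W$ were. ∎

# VII Discussion of some systems

1. **Isospectral billiard.** Each of the two drums of [10] consists of seven triangles with sides $(1,1,\sqrt2)$ related by reflections. It is commensurate, so all parts of Theorem 2 apply. In [1] the skewness was found to be $-0.172$ at low and $-0.366$ at higher energies, and the statistics had not yet become stationary. Theorem 2 shows that the distribution, the skewness and the kurtosis all converge, and that the limiting skewness is negative. Part (iii) also proves for this billiard the relation $\Sigma^2\simeq2D$, which is derived in [1] under an independence assumption.

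2. **L-shaped billiard.** For three unit squares the unfolding is tiled by three squares of side $2$, and $S$ and $S'$ are distinct transpositions. A primitive direction $(m,k)$ gives a member of a basis of the free fundamental group of the punctured torus. Its permutation is not the identity, since the symmetric group on three objects is not cyclic, and its sign is $(-1)^{m+k}$. It is therefore a 3-cycle if $mk$ is odd, and a transposition otherwise. The limit in (4) becomes

   $$\frac1{4\pi^{3/2}}\sum_{\mathbf n\in\mathbf Z^2\setminus\{0\}}\frac{\nu(\mathbf n)}{|\mathbf n|^{3/2}}\cos\Big(2\lambda|\mathbf n|-\frac{3\pi}4\Big).$$

   Here $\mathbf n=j(m,k)$ with $(m,k)$ primitive and $j\ge1$. If $mk$ is even, then $\nu=2+(-1)^j$. If $mk$ is odd, then $\nu=3$ for $3\mid j$ and $\nu=0$ otherwise.

3. **Further polygons.** The regular hexagon, the $\pi/3$ rhombus and all polyominoes are commensurate. The same holds for every square-tiled surface, whatever its genus.

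# VIII Summary

We have proven that every almost integrable billiard and every tiled surface has a non-Gaussian limit distribution of its mode fluctuations. The distribution is determined by the lengths and areas of the families of periodic orbits. Diffraction contributes neither to it nor to the leading term of the variance. This carries the rigorous part of the criterion of [1] beyond integrable systems, and it settles the one pseudo-integrable example of that work.

The proof uses the tiling through the invariance of $S$ under integer shifts of the transverse momentum. It does not cover general rational polygons, and it does not address the conjectured Gaussian law for chaotic systems.
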